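\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On cylinders in strata of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Hook characters are used to find the large genus distribution of the number
of cylinders of a random square-tiled surface in every non-hyperelliptic
component of every stratum of quadratic differentials with no poles or few
poles, proving a conjecture of Delecroix, Goujard, Zograf, and Zorich and
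its strengthening by Duryev, Goujard, and Yakovlev.
\end{abstract}
\maketitle

\section{Introduction}
Let $\cC$ be a non-hyperelliptic component of a stratum
$\mathcal Q(\mu_1-2,\ldots,\mu_n-2)$ of quadratic differentials of genus $g$
with $b$ simple poles, so its dimension is
\[d=2g-2+n=(\mu_1+\ldots+\mu_n)/2.\]
A square-tiled surface in $\cC$ is one glued from unit squares by
translations and half-turns. Its horizontal saddle connections cut it into
cylinders. Let $P_\cC(k)$ be the limit, as $N\to\infty$, of the proportion
with $k$ cylinders among the surfaces with at most $N$ squares.

The principal stratum $\mathcal Q(1^{4g-4})$ is well understood. Using
Aggarwal's estimates for intersection numbers \cite{Agg}, Delecroix, Goujard,
Zograf, and Zorich \cite{DGZZ} obtained for it the mod-Poisson convergence
\begin{equation}\label{modP}
 d^{-(t-1)/2}\sum_k P_\cC(k)t^k\longrightarrow\frac{\sqrt\pi}{\Gamma(t/2)}
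 \qquad(g\to\infty)
\end{equation}
with radius $8/7$. They also showed that, with probability tending to $1$,
all singularities lie on one horizontal leaf and on one vertical leaf. For
other strata there are results on one-cylinder surfaces \cite{DGZZ1}, and
Duryev, Goujard, and Yakovlev \cite{DGY} have a volume formula when every
$\mu_i$ is odd. This leaves two questions about strata of large genus in
which poles are absent or few.
\begin{enumerate}[\it {Question} 1.\ ]
\item Does \eqref{modP} hold uniformly in $\cC$, on a disk $|t|<R$ with $R>1$?
\item Does the statement about leaves hold uniformly in $\cC$?
\end{enumerate}
A positive answer to the first is Conjecture 2 of \cite{DGZZ}, and a
positive answer to both is Conjecture 8.1 of \cite{DGY}.

We prove both whenever $b\le d^{1/10000}$. For Question 1,
Theorem~\ref{main} gives
\begin{equation}\label{answer}
 \sum_k P_\cC(k)t^k=d^{(t-1)/2}
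 \left(\frac{\sqrt\pi}{\Gamma(t/2)}+O\left(\frac{(1+b)^2|t|}{d}\right)\right),
\end{equation}
uniformly in $\cC$ and for $t$ in any compact subset of $\mathbb C$. So the
radius is infinite, which improves on $8/7$ for the principal stratum, and
for $b=0$ the relative error is $O(1/d)$ on compact subsets of $|t|<2$. For
Question 2, Theorem~\ref{leaf} shows that the probability of failure is
$O((1+b)^2/d)$.

The method comes from Miller's work on Foulkes characters \cite{Miller},
including his proof of Zagier's theorem \cite{Zagier}. There a long cycle
removes every character but the hooks, and cycles are counted by coloring
them and treating the number of colors as a variable. We use one long cycle
for each end of each cylinder. The resulting hooks give a bound that lets us
replace the class of type $\mu$ by the sum of all hooks times a correction of
small degree. For the replacement, a coloring argument gives an exact formula.

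Some other ideas are also borrowed. Character bounds were applied to random
gluings of polygons in \cite{Gamburd,CP}, and gluings were explored edge by
edge in \cite{BCP}. Our exact formula builds on a calculation of
Di~Francesco, Itzykson, and Zuber \cite{DIZ} in Kontsevich's model
\cite{Kon}. The degenerate diagrams that we first include and then remove
are in the spirit of the completed volumes of \cite{DGY}.

Section~\ref{ribbon} treats ribbon graphs, and Section~\ref{cylinders} glues
cylinders to them.

\section{Ribbon graphs}\label{ribbon}
We use the notation of \cite{Mac} for symmetric functions. We write $H_j$
for the part of $H$ of degree $j$, $H[X\pm1]$ for the result of substituting
$p_j\pm1$ for each $p_j$, and $\|H\|$ for the sum of the absolute values of
the coefficients of $H$ in the basis $p_\nu$. Let $q_0=1$ and
\[q_m=2\sum_{r=0}^{m-1}s_{(m-r,1^r)},\qquad\text{so}\qquad
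 \sum_m q_mz^m=\exp\Big(2\sum_{j\text{ odd}}\frac{p_jz^j}{j}\Big).\]
In particular $\omega q_m=q_m$ and $\|q_m\|\le2$.

\begin{definition}
Fix $\sigma\in S_{2d}$ of cycle type $\mu$, and call $1,\ldots,2d$
half-edges. A \emph{matching} is a fixed-point-free involution $\alpha$. Its
cycles are the \emph{edges}, and the cycles of $\sigma\alpha$ are the
\emph{faces}. Given edge lengths $\ell\in\mathbb R_{>0}^d$, the length of a
face is the sum, over its half-edges, of the lengths of their edges. A
\emph{numbered graph} is a matching with a numbering $C_1,\ldots,C_f$ of its
faces. Its \emph{table} is $N=(|C_a\cap\alpha C_{a'}|)_{a,a'}$, and its
\emph{measure} is the image of $d\ell$ under the face lengths
$(L_1,\ldots,L_f)$.
\end{definition}

The measure depends only on the table. Let $c_N(p_\mu)$ be the number of
numbered graphs with table $N$, and let $\cN_f(p_\mu)$ be the sum of the
measures of those with $f$ faces. Extend both linearly to all $H$ of degree
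$2d$. A matching with $f$ faces requires $\sgn\sigma=(-1)^{d+f}$, so
\begin{equation}\label{parity}
 c_N(\omega H)=(-1)^{d+f}c_N(H),\qquad \cN_f(\omega H)=(-1)^{d+f}\cN_f(H).
\end{equation}

\subsection{Fourier coefficients}
\begin{theorem}\label{fourier}
For $d\ge2$ and $\lambda\vdash2d$, summing over $f$-by-$f$ tables,
\[\sum_N|c_N(s_\lambda)|\le d^{O(f^2)}\,(2d-1)!!\,\chi_\lambda(1)^{-1/2}.\]
\end{theorem}

\begin{proof}
For each of the at most $(2d)^f$ lists of sizes $i_1,\ldots,i_f$, fix a set
partition $C_1,\ldots,C_f$ with these sizes. Let $T_a$ be $1/i_a!$ times the
sum of all $i_a$-cycles on $C_a$. Since
$s_\lambda=\sum_\sigma\chi_\lambda(\sigma)p_\sigma/(2d)!$, a table with these
row sums has
\[c_N(s_\lambda)=\sum_\alpha\chi_\lambda(T_1\cdots T_f\alpha),\]
summed over the matchings with $|C_a\cap\alpha C_{a'}|=N_{aa'}$. The hook
expansion of a long cycle reads
\[p_i=\sum_{r=0}^{i-1}(-1)^rs_{(i-r,1^r)}=\sum_{r=0}^{i-1}(-1)^r(i-r)h_{i-r}e_r.\]
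So $T_a=\sum_r(-1)^r(1-r/i_a)E_r$, where $E_r$ is the average, over
$r$-subsets of $C_a$, of the idempotent that antisymmetrizes the subset and
symmetrizes its complement in $C_a$. It is therefore enough to bound
$\sum_\alpha|\chi_\lambda(\epsilon\alpha)|$, where $\epsilon$ is the
idempotent of a linear character of a Young subgroup $K$ with at most $2f$
blocks, of sizes $n_a$ say.

The function $|\chi_\lambda(\epsilon x)|$ is constant on the double cosets
$KxK$. These are indexed by tables $N$ for the blocks, so their number $m$
is $d^{O(f^2)}$. The double coset of $N$ has $\prod n_a!^2/\prod N_{aa'}!$
elements, and the number of matchings in it is zero or
\[\frac{\prod n_a!}{\prod N_{aa'}!}\prod_{a<a'}N_{aa'}!\prod_a(N_{aa}-1)!!
 \le\frac{\prod n_a!}{\prod\sqrt{N_{aa'}!}}=|KxK|^{1/2}.\]
By Cauchy--Schwarz and Schur orthogonality,
\[\Big(\sum_\alpha|\chi_\lambda(\epsilon\alpha)|\Big)^2
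 \le m\sum_{x\in S_{2d}}|\chi_\lambda(\epsilon x)|^2
 =m\,(2d)!\,\frac{\chi_\lambda(\epsilon)}{\chi_\lambda(1)}.\]
Finally, $\chi_\lambda(\epsilon)^2\le\dim\epsilon\mathbb C[S_{2d}]\epsilon\le m$
and $(2d)!\le2d\,(2d-1)!!^2$.
\end{proof}

\subsection{The sum of all hooks}
For a symmetric function $G$ of degree less than $d$, not necessarily
homogeneous, let
\[P(G)=\frac12\sum_jq_{2d-j}G_j,\qquad F=G[X+1],\qquad F^*=(\omega G)[X+1].\]

\begin{definition}
For $\nu\vdash2e$ and $\Re z>0$, fix a permutation of type $\nu$. For each of
its matchings, each $I\subset\{1,\ldots,f\}$, and each injection of $I$ into
the set of faces, form the following measure on $\mathbb R_{>0}^f$. In the
coordinates $L_a$ with $a\in I$ it is the image of $\prod(-e^{-zL})\,d\ell$,
the product being over the lengths of the faces missed by the injection. In
each other coordinate it is $2\sinh(zL_a)\,dL_a/L_a$. Let $\Psi_f(p_\nu;z)$
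be the sum of these measures, and extend linearly.
\end{definition}

An edge with both half-edges in missed faces contributes $1/(2z)$ on
integration, and every other edge has length at most some $L_a$. So
$z^e\Psi_f(p_\nu;z)$ extends to an entire function of $z$. Put
$a_r=(2r-1)!!/2^{r+1}$.

\begin{theorem}\label{exact}
For any $c>0$, as measures on $\mathbb R_{>0}^f$,
\[\cN_f(P(G))=\sum_e\frac{a_{d-e}}{2\pi i}\int_{\Re z=c}
 z^{e-d-1}\,\Psi_f\big(F_{2e}+(-1)^{d+f}F^*_{2e};z\big)\,dz.\]
\end{theorem}

\begin{proof}
For $m\ge1$, define
\[Q_mH=\sum_jx_j^m\prod_{i\ne j}\frac{x_j+x_i}{x_j-x_i}\,
 H(x_1,\ldots,\widehat{x_j},\ldots,x_N).\]
Then $Q_m1=q_m/2$ by \cite[III.2]{Mac}. Expanding $G$ in powers of $x_j$ in
the $j$-th summand gives $P(G)=\sum_jQ_{2d-j}F_j$.

For a function $\varphi$ of the face length, put
$\langle p_\nu\rangle_\varphi=\sum_\alpha\int\prod_{\rm faces}\varphi(L)\,d\ell$.
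Take $\varphi(L)=\sum_{a=1}^Ne^{-w_aL}$ with distinct $w_a>0$. By Wick's
formula, $\langle H\rangle_\varphi$ is the expectation of $H$ at the
eigenvalues of a Hermitian matrix $Y$ with density proportional to
$\exp(-\Tr({\rm diag}(w)Y^2))$. By the Harish-Chandra--Itzykson--Zuber
formula \cite{IZ}, the eigenvalue density is a constant depending on $N$ times
\[\prod_a\sqrt{w_a}\prod_{a<a'}\frac{w_{a'}+w_a}{w_{a'}-w_a}
 \prod_{i<j}\frac{x_i-x_j}{x_i+x_j}\,\det\big(e^{-w_ax_j^2}\big).\]
The product in the $j$-th summand of $Q_mH$ cancels the fractions containing
$x_j$. Expanding the determinant along column $j$, we get
$\langle Q_mH\rangle_\varphi=0$ for odd $m$, and
\[\langle Q_{2r}H\rangle_\varphi=(2r-1)!!\sum_a(2w_a)^{-r}
 \prod_{a'\ne a}\frac{w_{a'}+w_a}{w_{a'}-w_a}\,
 \langle H\rangle_{\varphi-e^{-w_aL}},\]
the constant being fixed by $Q_21=p_1^2$. The right side is $-a_r$ times the
sum of the residues at the $w_a$ of
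\begin{equation}\label{rational}
 z^{-r-1}\prod_a\frac{w_a+z}{w_a-z}\,\langle H\rangle_{\varphi-e^{-zL}},
\end{equation}
and in this form the identity persists when some $w_a$ coincide.

Now take $f$ values $w_a$ with large multiplicities $n_a$. The zeros of the
product in \eqref{rational} cancel the poles at the $-w_a$, and there is no
residue at infinity. So $\langle Q_{2r}H\rangle_\varphi$ is $a_r$ times the
residue at $0$. Both are polynomials in the $n_a$, and we compare
coefficients of $n_1\cdots n_f$. Since $\log\frac{w+z}{w-z}$ is the Laplace
transform of $2\sinh(zL)/L$, uniqueness of Laplace transforms gives
\begin{equation}\label{coefficient}
 \cN_f(P(G))=\sum_ea_{d-e}\,[z^d]\,z^e\Psi_f(F_{2e};z).
\end{equation}

Fix $G$, of degree $j$, and pair \eqref{coefficient} with a continuous
function of compact support. Then $z^e\Psi_f$ becomes a finite sum of terms
$z^r\int e^{zu}m(du)$, with $0\le r\le e$ and $m$ a compactly supported signed
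measure. Extracting $[z^d]$ turns $z^re^{zu}$ into $u^{d-r}/(d-r)!$, and
integrating against $z^{-d-1}dz/2\pi i$ along $\Re z=c$ gives the same for
$u>0$ and gives zero for $u\le0$. So \eqref{coefficient} becomes
$A_G(d)+(-1)^dA'_G(d)$, where the first term comes from $u>0$ and equals the
line integral, and the second comes from $u<0$.

After division by $a_{d-j}/d!$, each of $A_G,A'_G,A_{\omega G},A'_{\omega G}$
is a finite sum of polynomials in $d$ times integrals
$\int_{(0,C]}u^{d-j}m(du)$. Divided further by $C^d$ and a power of $d$,
such a sum is bounded and analytic on $\Re d>j$. So it vanishes identically
if it vanishes on an infinite arithmetic progression. By \eqref{parity},
\[A_{\omega G}-(-1)^fA'_G=(-1)^d\big((-1)^fA_G-A'_{\omega G}\big)\]
for all integers $d>j$. Taking even $d$ and odd $d$ separately, we conclude
that $A'_G=(-1)^fA_{\omega G}$.
\end{proof}

\subsection{Replacing the class by hooks}
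From now on $d$ is large, $C$ denotes various constants, and
\[\gamma=10^{-4},\qquad b=|\{i\mid\mu_i\le2\}|,\qquad\Delta=(1+b)^2/d.\]
Parts equal to $2$ are marked points; they are needed only in proofs.

Suppose $b\le d^{5\gamma}$. Let $\beta_i$ count the sets of at most $i$
half-edges that are disjoint unions of cycles of $\sigma$ of length at most
$2$ and runs $x,\sigma x,\ldots,\sigma^{r-1}x$ of length $r\ge3$. Then
$\beta_2\le(1+b)^2$ and $\beta_4=O((1+b)d)$. The generating function of these
sets by size is at most $\exp(by+2d\sum_{r\ge3}y^r)$, and taking
$y=d^{-1/3}$ gives $\beta_i=O(d^{i/3})$. Hence, for fixed $C$,
\begin{equation}\label{small}
 \sum_{1\le j\le Cd^{5\gamma}}(Cj)^{6j}\beta_{2j}\,d^{-j}=O(\Delta),
\end{equation}
and for fixed $J$ the terms with $j>J$ add up to $O(d^{-J/3})$.

\begin{proposition}\label{replace}
Let $b\le d^{5\gamma}$ and $s=\lfloor d^{5\gamma}\rfloor$. There is a $G$ of
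degree at most $6s$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $F_0=2$ and $F_0^*=0$. The sum $\|F_j\|+\|F_j^*\|$ is at most
$4\beta_j$ for $j\le s$, and at most $(Cd^{1/3})^j$ for $j>s$.
\item If $f\le4d^{2\gamma}$ and $\sgn\sigma=(-1)^{d+f}$, then
$\sum_N|c_N(p_\mu-P(G))|\le e^{-s}(2d-1)!!$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\equiv$ for agreement in degrees at most $s$. Let $F'$ be the part of
degree at most $s$ of $2p_\mu[X+1]\sum_j(-1)^jq_j$, so $\|F'_j\|\le4\beta_j$.
Let $\psi(y)$ be $(1+y/2)^{s+1}$ times the Taylor polynomial of degree $s$ of
$(1+y/2)^{-s-1}$. Put $F=\psi(p_2)F'$ and $G=F[X-1]$. Then $F\equiv F'$. We
get $F^*$ from $F$ by substituting $-p_j-2$ for each $p_j$ with $j$ even, so
$F^*$ is divisible by $p_2^{s+1}$. The norms of $F,F^*,G$ are at most
$C^sd^{s/3}$. This proves (i).

For $m>s$ we have $q_m[X+1]\equiv2\sum_jq_j$. Therefore
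\[P(G)[X+1]\equiv2p_\mu[X+1],\qquad(\omega P(G))[X+1]\equiv0.\]
For $H$ of degree $2d$ and $\lambda_1\ge2d-s$, the Jacobi--Trudi formula
shows that $\langle H,s_\lambda\rangle$ depends only on $H[X+1]$ in degrees
at most $s$. So $\langle P(G),s_\lambda\rangle$ is $2\chi_\lambda(\sigma)$
when $\lambda_1\ge2d-s$, and is $0$ when $\lambda'_1\ge2d-s$. By
\eqref{parity}, the contributions of these $\lambda$ to $c_N(p_\mu-P(G))$
cancel in conjugate pairs.

Every other $\lambda$ has $\chi_\lambda(1)\ge(d/4s)^s$. Indeed, assume
$\lambda_1\ge\lambda_1'$. If $\lambda_1\ge d/4$, then a subdiagram made of
the first row and $s$ more boxes has at least $\binom{\lambda_1}{s}$ standard
tableaux. Otherwise the hook formula gives $\chi_\lambda(1)\ge(4/e)^{2d}$.

By Larsen and Shalev \cite[Thm.~1.1]{LS}, a permutation in $S_M$ with at most
$M^\delta$ points in cycles of length $1$ or $2$ has
$|\chi(\sigma)|\le\chi(1)^{1/3+\delta+o(1)}$, uniformly in irreducible
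$\chi$. So $|\chi_\lambda(\sigma)|\le\chi_\lambda(1)^{0.35}$. For
$|\nu|\le6s$, the product $q_mp_\nu$ involves only shapes with Durfee size at
most $6s+1$, and these have at most $12s+2$ removable rim hooks of each
length. By the Murnaghan--Nakayama rule, our remaining $\lambda$ satisfy
\[|\langle P(G),s_\lambda\rangle|\le\|G\|(12s+2)^{6s}\le\chi_\lambda(1)^{0.35}.\]
Also $\sum_\lambda\chi_\lambda(1)^{-u}=O(1)$ for fixed $u>0$, by Liebeck and
Shalev \cite{LiS}. So Theorem~\ref{fourier} bounds the sum in (ii) by
$d^{O(f^2)}(d/4s)^{-s/10}(2d-1)!!$, and $f^2=o(s)$.
\end{proof}

\subsection{}
We also need to know that faces border one another in the expected proportions.

\begin{proposition}\label{mixing}
Let $b\le d^{5\gamma}$ and $y\ge b+\log d$. For all but a proportion $e^{-y}$
of the matchings, any two unions of faces $U,V$ that are equal or disjoint
satisfy
\[\left|\sqrt{|U\cap\alpha V|}-\sqrt{|U||V|/2d}\,\right|\le C\sqrt y.\]
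\end{proposition}

\begin{proof}
Color the half-edges with three colors, and give $x$ the type
$(c(x),c(\sigma x))$. The coloring is constant on faces exactly when $\alpha$
reverses types, and then the number $N_{aa'}$ of half-edges of type $(a,a')$
is $|U_a\cap\alpha U_{a'}|$, where the $U_a$ are the color classes.

Fix a symmetric $N$ and put $A_{aa'}=\sqrt{N_{aa'}/2d}$. There are at most
$\prod_i\Tr A^{\mu_i}/\prod A_{aa'}^{N_{aa'}}$ colorings with these counts,
and each admits at most $\prod\sqrt{N_{aa'}!}$ matchings. Let $\rho$ be the
top eigenvalue of $A$. As $\Tr A^2=1$, we have $\Tr A\le\sqrt3$ and
$\Tr A^j\le\rho^{j-2}$ for $j\ge2$. By Stirling's formula, the proportion of
matchings admitting such a coloring is at most $d^{O(1)}3^{b/2}\rho^{d/2}$.

There are $d^{O(1)}$ tables, so outside a proportion $e^{-y}$ only tables
with $1-\rho^2\le Cy/d$ occur. Then $A$ is within $\sqrt{Cy/d}$, in Euclidean
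norm, of $\rho uu^t$ for a non-negative unit vector $u$. Comparing norms of
rows gives $u_a=\sqrt{|U_a|/2d}+O(\sqrt{y/d})$, and comparing entries
finishes the proof.
\end{proof}

\section{Cylinders}\label{cylinders}
\subsection{Diagrams}
A \emph{diagram} $D$ with $k$ cylinders is a numbered graph with $2k$ faces,
in which $C_{2a-1}$ and $C_{2a}$ are regarded as the ends of cylinder $a$.
Let $B$ be the $k$-by-$d$ matrix of the map
$\ell\mapsto(L_{2a}-L_{2a-1})_a$. Each column is a signed sum of two unit
vectors, so $B$ is the incidence matrix of a signed graph whose vertices are
the cylinders. It has rank $k$ unless the rows of some component have a
vanishing signed sum, which means that the horizontal foliation is
orientable on that component.

A \emph{coloop} is an edge that belongs to every basis of columns, or
equivalently one whose length vanishes on $\ker B$. We call $D$
\emph{proper} if its signed graph is connected, has rank $k$, and has no
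coloop.

\begin{definition}
Let $v(L)=(L/(e^L-1))^{1/2}$. Given a measure $\cN$ on $\mathbb R_{>0}^{2k}$,
push $\prod_av(L_a)\,\cN$ forward by $(L_{2a}-L_{2a-1})_a$, and let $u$ be
the density of the absolutely continuous part. With $\xi$ a standard
Gaussian vector in $\mathbb R^k$, put
\[[\cN]=\lim_{\varepsilon\downarrow0}\mathbf E\,u(\varepsilon\xi).\]
Let $W(D)$ be this value for the measure of $D$. Let $2^kk!\,Z_k$ be the sum
of $W(D)$ over all diagrams with $k$ cylinders, and let $2^kk!\,V_k$ be the
sum over the proper ones.
\end{definition}

If $B$ has rank less than $k$, then $W(D)=0$. Otherwise choose a basis of
columns, with determinant $\pm m$, and solve $B\ell=\varepsilon\xi$ for the
basis edges in terms of the $d-k$ free edges. Only the coloops have lengths
independent of the free edges. So the limit exists, and
\begin{equation}\label{W}
 W(D)=\mathbf P(\text{all coloops have positive length})\cdot\frac1m
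 \int_{B\ell=0,\ \ell\ge0}\prod_av(L_a)\,d\ell_{\rm free}.
\end{equation}
Since $v(L)\le\sqrt d\,e^{-(1-1/d)L/2}$ and $\sum L_a=2\sum\ell$, we have
\begin{equation}\label{crude}
 0\le W(D)\le4d^k.
\end{equation}

\begin{proposition}\label{count}
$P_\cC(k)$ is proportional to the part of $V_k$ that comes from diagrams of
surfaces in $\cC$.
\end{proposition}

\begin{proof}
This is the usual count by cylinder diagrams \cite{DGZZ1}. Label the
singularities, and weight surfaces by the reciprocals of the orders of their
automorphism groups; neither changes the limiting proportions. Choose a
first horizontal ray at each singularity, in $\prod\mu_i$ ways, and number
the ends of the cylinders, in $2^kk!$ ways. A surface then amounts to a
proper diagram, a positive integer vector $\ell\in\ker B$, and for each
cylinder a positive height and one of $L_{2a}$ twists. The diagram
determines the component, since its real parameters form a connected set.

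Weighting by $e^{-\varepsilon\cdot\rm area}$, the sum for one diagram is
$\sum_\ell\prod_aL_{2a}/(e^{\varepsilon L_{2a}}-1)$. The columns of $B$ span
the vectors in $\mathbb Z^k$ with even sum, a lattice of index $2$, so this
Riemann sum is $(2W(D)+o(1))\varepsilon^{-d}$. Karamata's Tauberian theorem
completes the proof.
\end{proof}

Fix $T\ge1$. All estimates below are uniform for $|t|\le T$. We call a
quantity \emph{negligible} if it is $O((2d-1)!!\,d^{-A})$ for every $A$.

\subsection{All diagrams}
\begin{theorem}\label{Z}
If $b\le d^{5\gamma}$, $\sgn\sigma=(-1)^d$, and
$d^\gamma\le\kappa\le2d^{2\gamma}$, then
\[\sum_{k\le\kappa}Z_kt^k=(2d-1)!!\,d^{t/2-1}
 \left(\frac1{\Gamma(t/2)}+O(\Delta)\right).\]
\end{theorem}

\begin{proof}
By Proposition~\ref{replace} and \eqref{crude}, replacing $p_\mu$ by $P(G)$
makes a negligible change. We apply $[\,\cdot\,]$ to Theorem~\ref{exact},
with $c=1/2-1/d$.

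Consider a term of $\Psi_{2k}(H;z)$ with $H$ of degree $2e$. A cylinder with
neither end in $I$ contributes the factor $2\theta(z)$, where
\begin{equation}\label{theta}
 \theta(z)=\frac12\int_0^\infty\frac{(2\sinh zL)^2}{L(e^L-1)}\,dL
 =-\frac12\sum_{h\ge1}\log\Big(1-\frac{4z^2}{h^2}\Big)
 =\frac12\log\frac{2\pi z}{\sin2\pi z}.
\end{equation}
By the exponential formula,
\[\sum_k\frac{t^k}{2^kk!}\,[\Psi_{2k}(H;z)]=e^{t\theta(z)}\,Y_H(z,t).\]
Here $Y_1=1$, and $Y_{p_\nu}$ is a sum over matchings and over ways of giving
each face one of three roles:
\begin{enumerate}[\rm(a)]
\item it is missed, with weight $-e^{-zL}$;
\item it is joined to an end outside $I$, with weight $2t\sinh(zL)/(e^L-1)$;
\item it is joined to another face, the pair having weight $t\,v(L)^2$.
\end{enumerate}
Each term is an integral as in \eqref{W}, with one constraint for each pair
in (c) and with a probability factor independent of $z$ and $t$, or is zero
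if the constraints are dependent.

For $1/4\le\Re z\le3/4$ and $|t|\le2T$, the weight per face is at most
$C|z|e^{-L/4}$. There are at most $2e$ faces, $(2e)^e$ matchings, and
$(2e+2)^{2e}$ assignments of roles. So $Y_H$ is analytic there, and for
$e\ge1$,
\begin{equation}\label{Y}
 |Y_H(z,t)|\le\|H\|\,(Ce|z|)^{3e}.
\end{equation}
On $\Re z=c$ the densities before the limit in $\varepsilon$ are likewise
bounded by a constant depending on $d$ times $|z|^{2k}$, and the singular
parts lie on fixed null sets. This justifies passing $[\,\cdot\,]$ through
the integral. We obtain
\begin{equation}\label{line}
 \frac{[\cN_{2k}(P(G))]}{2^kk!}=\frac{a_d}{2\pi i}\int_{\Re z=c}
 z^{-d-1}\,[t^k]\big(e^{t\theta(z)}Y(z,t)\big)\,dz,
\end{equation}
where
\[Y=\sum_e\frac{a_{d-e}}{a_d}\,z^e\,Y_{F_{2e}+(-1)^dF^*_{2e}}.\]

Let $\mathcal R$ be the rectangle $1/4\le\Re z\le3/4$, $|\Im z|\le1/2$. Since
$a_{d-e}/a_d\le(C/d)^e$, Proposition~\ref{replace}(i), \eqref{small}, and
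\eqref{Y} give $Y=2+O(\Delta)$ on $\mathcal R$. On the part of the line
outside $\mathcal R$ we have $|z|\ge0.7$, and the coefficient in
\eqref{line} is at most $(d|z|)^{O(s)}$. So this part is negligible. On the
part inside $\mathcal R$ we have $e^{t\theta}=O(d^{C})$ for $|t|\le2T$. By
Cauchy's estimate we may sum over all $k$ there, instead of over
$k\le\kappa$, with negligible error.

On $\mathcal R$ slit along $[1/2,3/4]$,
\[e^{t\theta(z)}Y(z,t)=2(1-2z)^{-t/2}\big(1+O(|1-2z|+\Delta)\big).\]
Move the segment to a Hankel contour at distance $1/d$ from the slit, joined
to the endpoints along the boundary of $\mathcal R$. Singularity analysis
\cite{FO} gives $2^{d+1}a_d\,d^{t/2-1}(1/\Gamma(t/2)+O(\Delta))$, and
$2^{d+1}a_d=(2d-1)!!$.
\end{proof}

\subsection{Proper diagrams}
\begin{theorem}\label{V}
If $b\le d^\gamma$, $\sgn\sigma=(-1)^d$, and
$\kappa=\lfloor d^{2\gamma}\rfloor$, then Theorem~\ref{Z} holds with $V_k$ in
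place of $Z_k$.
\end{theorem}

\begin{proof}
We count diagrams up to the $2^kk!$ renumberings, and we write
$Z^\sigma_\kappa(t)$ and $V^\sigma_\kappa(t)$ for the two truncated sums.

Let $\Omega$ be a set of $2j$ half-edges with a matching $\alpha'$, extended
by the identity. Call the cycles of $\sigma\alpha'$ inside $\Omega$
\emph{closed}. An \emph{outer part} $O$ consists of $\Omega$, $\alpha'$, and
a division of the closed faces into $k(O)$ pairs, subject to two conditions.
The matrix $B_O$ of length differences must have rank $k(O)$, and every edge
of $\alpha'$ with a half-edge outside the closed faces must be a coloop of
$B_O$. Define $w(O)$ from $B_O$ and the closed faces by \eqref{W}, so
$0\le w(O)\le C^j$.

Let $\sigma_O$ be the first return of $\sigma\alpha'$ to the complement of
$\Omega$. It has at most $b+2j$ cycles of length $1$ or $2$. Together with a
proper diagram $D'$ for $\sigma_O$, the outer part forms a diagram $D$ for
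$\sigma$. Its matrix is block triangular, with the same coloops as $B_O$, and
the edges of $O$ bordering $D'$ have length zero in \eqref{W}. So
$W(D)=w(O)W(D')$.

Conversely, take $D$ with $k\le\kappa$ and $W(D)>0$. By \eqref{crude} we may
assume that $\alpha$ satisfies Proposition~\ref{mixing} with $y=\kappa^2$.
Delete the coloops, of which there are at most $k$, from the signed graph.
The faces of any union of the resulting components share at most $k$ edges
with the other faces. So one component has all but $O(\kappa^2)$ half-edges.
It has full rank, for otherwise its faces would split into two classes, the
larger class $U$ having $|U\cap\alpha U|\le2k$. It has no coloops of its own,
and each of its faces retains an edge because $W(D)>0$. So it is a proper
diagram $D'$, and the other edges form an outer part. Since $D'$ is recovered
from $D$ as the large component, we have, up to a negligible error,
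\begin{equation}\label{recursion}
 Z^\sigma_\kappa(t)=V^\sigma_\kappa(t)+\sum_{O:\ 1\le j\le C\kappa^2}
 w(O)\,t^{k(O)}\,V^{\sigma_O}_{\kappa-k(O)}(t).
\end{equation}

To count outer parts, consider a maximal run $x_1,\ldots,x_r$ of $\sigma$ in
$\Omega$ that is not a whole cycle. Neither $x_1$ nor $\alpha'x_r$ is in a
closed face. If $r=1$, this gives a zero column of $B_O$, which is not a
coloop. If $r=2$, the edges of $x_1$ and $x_2$ are coloops with equal
columns, so they coincide, and $\{x_2\}$ is a closed face. No other column is
parallel to this one, so the face paired with $\{x_2\}$ avoids all such runs
of length $2$.

Thus, if there are $i$ such runs of length $2$ and $j'=j-i$, then $i\le2j'$.
There are at most $(2d)^i\beta_{2j'}$ choices of $\Omega$, and then at most
$(2j)^{2j}$ matchings and pairings. By \eqref{small},
\begin{equation}\label{outer}
 \sum_{O:\ 1\le j\le C\kappa^2}w(O)\,T^{k(O)}\,
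 \frac{(2d-2j-1)!!}{(2d-1)!!}=O(\Delta),
\end{equation}
and the terms with $j>3J$ add up to $O(d^{-J/3})$.

By positivity and Theorem~\ref{Z},
\begin{equation}\label{positive}
 |V^{\sigma_O}_{\kappa-k(O)}(t)|\le Z^{\sigma_O}_\kappa(T)
 =O\big((2d-2j-1)!!\,d^T\big).
\end{equation}
So, with error $O((2d-1)!!\,d^{-T-2})$, we may restrict \eqref{recursion} to
$j$ bounded in terms of $T$. Solve it for $V^\sigma_\kappa$, and substitute
the result into itself a fixed large number of times. This changes $d$, $b$,
and $\kappa$ by bounded amounts, so the same estimates apply at each step.
By \eqref{outer}, each step gains a factor $O(\Delta)$. Bound the last terms
by \eqref{positive} and the others by Theorem~\ref{Z}; those for a
permutation of the wrong sign are zero. We get
\[V^\sigma_\kappa(t)=Z^\sigma_\kappa(t)
 +O\big(\Delta\,(2d-1)!!\,|d^{t/2-1}|\big).\qedhere\]
\end{proof}

\subsection{Diagrams with many cylinders}
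For a diagram, write $i_a=|C_a|$ and $n_a=i_{2a-1}+i_{2a}$.

\begin{proposition}\label{density}
For a proper diagram,
\[W(D)\le C^k\det(BB^t)^{-1/2}\prod_an_a\,
 e^{-|i_{2a}-i_{2a-1}|/(8\sqrt{n_a})}.\]
\end{proposition}

\begin{proof}
On $\ker B$ we have
$v(L_{2a-1})v(L_{2a})\le8n_a\exp(-L_{2a}+L_{2a}/8n_a)$. Multiply this by
$1=\exp(\pm(L_{2a}-L_{2a-1})/8\sqrt{n_a})$, with sign opposite to that of
$i_{2a}-i_{2a-1}$. The integrand in \eqref{W} is then at most
$\prod8n_a\prod_ee^{-(1-u_e)\ell_e}$, where the numbers $u_e$ attached to the
edges satisfy
\[|u_e|\le\tfrac12,\qquad\sum u_e^2\le k,\qquad
 \sum u_e\le k-\sum_a\frac{|i_{2a}-i_{2a-1}|}{8\sqrt{n_a}}.\]
So $W(D)$ is at most $\prod8n_a\cdot\exp\sum(u_e+u_e^2)$ times the density at
$0$ of $B\ell$, for independent exponential variables $\ell_e$ of rates
$1-u_e$. This density is continuous at $0$ because there are no coloops.
Rudelson and Vershynin \cite[Thm.~1.1]{RV} proved that an orthogonal
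projection of rank $k$, applied to independent variables with densities at
most $K$, has density at most $(CK)^k$. So ours is at most
$C^k\det(BB^t)^{-1/2}$.
\end{proof}

\begin{theorem}\label{tail}
If $b\le d^\gamma$ and $k\ge d^{2\gamma}$, then $V_k\le(2d-1)!!\,k^{-k/5}$.
\end{theorem}

\begin{proof}
Reveal a uniformly random matching one edge at a time. Let $\alpha'$ be the
part revealed so far, and let the \emph{size} of a cycle of $\sigma\alpha'$
be its number of unmatched half-edges. Put $X=(k/\log d)^{1/3}$. Let $\Phi$
be the product, over the cycles, of $X^2$ for size $0$, of $X$ for sizes $1$
and $2$, and of $1$ otherwise. Initially $\Phi=X^b\le C^k$, and a matching
with $2k$ faces ends with $\Phi=X^{4k}$.

Suppose $R$ half-edges are unmatched, and we reveal the partner of one of
them. Either two cycles of sizes $m,m'$ merge into one of size $m+m'-2$, or
its cycle splits into two with sizes adding to $m-2$. A merge does not
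increase $\Phi$. A split multiplies $\Phi$ by at most $X^3$, and only six
partners can increase it. So the conditional expectation of $\Phi$ grows by
at most $1+6X^3/(R-1)$, and these factors have product at most $C^k$. It
follows that the number of diagrams with $k$ cylinders is at most
\begin{equation}\label{diagrams}
 (2d-1)!!\,C^kX^{-4k}(2k)^{2k}\le(2d-1)!!\,(k^{2/3}\log^2d)^k.
\end{equation}
Proposition~\ref{density} gives $W(D)\le(Cd/k)^k$, which settles the case
$k>d^{0.9}$.

Now let $k\le d^{0.9}$ and $\varepsilon=\gamma/20$. By \eqref{crude}, we may
assume Proposition~\ref{mixing} with $y=5k\log(2d)$. Let $U$ be the union of
the ends of the $\lceil\varepsilon k\rceil$ cylinders with the largest $n_a$.
Then $|U|\ge2\varepsilon d$ and $|U\cap\alpha U|\ge\varepsilon^2d/2$. Call a
face $C_a$ outside $U$ \emph{good} if $|C_a\cap\alpha U|\ge\varepsilon i_a/4$,
and \emph{bad} otherwise. By Proposition~\ref{mixing}, the union of the bad
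faces has $O(k\log d)$ elements. Hence
\begin{equation}\label{bad}
 \prod_{\rm bad}i_a\le(C\log d)^{2k}.
\end{equation}

Let $m_a$ be the number of edges from a cylinder $a$ outside $U$ to $U$.
Choosing one of them for each $a$ with $m_a>0$ gives independent columns of
$B$, and a basis has only $2^k$ subsets. By the Cauchy--Binet formula and
\eqref{bad},
\begin{equation}\label{det}
 \det(BB^t)\ge2^{-k}\prod_{a\text{ outside }U}\max(1,m_a)
 \ge(C\log d)^{-2k}(2d)^{-\lceil\varepsilon k\rceil}\prod_{a=1}^kn_a.
\end{equation}

Next fix the sizes $i_a$ and the indices of the good faces, the bad faces,
and the faces in $U$. For each good face choose a root
$y_a\in U\cap\alpha C_a$. There are at least $\varepsilon i_a/4$ valid
choices, among $2d$ candidates. Given the candidates, explore the good faces
in turn. Start from $\sigma y_a$ and follow $\sigma\alpha$ for $i_a-1$ steps,
revealing edges as needed. The half-edge $x$ reached must be matched to
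$y_a$. This edge has not been revealed before, since only points of good
faces are queried and $x$ is queried for the first time. Also
$R\ge\varepsilon^2d/2$, since $U\cap\alpha U$ is still unmatched. So this
forced step multiplies the conditional expectation of $\Phi$, restricted to
our event, by at most $CX^3/d\le Ck/d$.

After the good faces, reveal the other edges in any order, and number each
remaining face in at most $2k$ ways. This shows that the number of diagrams
with the fixed data is at most $C^k/\prod_{\rm good}i_a$ times the bound in
\eqref{diagrams}.

There are at most $9^k$ choices of the indices. Combining the last count with
Proposition~\ref{density}, \eqref{bad}, and \eqref{det}, we bound the
contribution of these diagrams to $V_k/(2d-1)!!$ by
\[\frac{(k^{2/3}\log^Cd)^k\,(2d)^{3\lceil\varepsilon k\rceil}}{k!}
 \left(\sum_{i,j\le2d}\frac{\sqrt{i+j}}{ij}\,
 e^{-|i-j|/(8\sqrt{i+j})}\right)^k.\]
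The inner sum is $O(\log d)$, and
$(2d)^{3\lceil\varepsilon k\rceil}\le k^{k/10}$. So the bound is at most
$k^{-(7/30-o(1))k}$.
\end{proof}

\subsection{The two questions}
We return to a non-hyperelliptic component $\cC$ of a stratum without marked
points.

\begin{theorem}\label{main}
Formula \eqref{answer} holds uniformly for $|t|\le T$ and for all $\cC$ with
$b\le d^{1/10000}$.
\end{theorem}

\begin{proof}
We may assume $d$ is large, and then so is $g$. Since $d=2g-2+n$, we have
$\sgn\sigma=(-1)^d$. By Theorems~\ref{V} and~\ref{tail},
\begin{equation}\label{total}
 \sum_kV_kt^k=(2d-1)!!\,d^{t/2-1}\left(\frac1{\Gamma(t/2)}+O(\Delta)\right).
\end{equation}

By Lanneau's classification \cite{Lanneau}, a stratum of genus at least $5$
is connected, unless it belongs to one of three families with $n\le4$ that
have one hyperelliptic component and one other. The hyperelliptic involution
permutes the half-edges freely and commutes with $\sigma$ and $\alpha$. For
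$n\le4$ the centralizer of $\sigma$ has $O(d^4)$ elements, and a
fixed-point-free involution commutes with at most $4^dd^{d/2}$ matchings. By
\eqref{crude} and Theorem~\ref{tail}, the hyperelliptic contribution to
\eqref{total} is negligible.

Now use Proposition~\ref{count} and divide by the value at $t=1$. The error
term vanishes at $t=0$, so the Schwarz lemma supplies the factor $|t|$.
\end{proof}

\begin{theorem}\label{leaf}
For $b\le d^{1/10000}$, the singularities of a random square-tiled surface in
$\cC$ all lie on one horizontal leaf, and all lie on one vertical leaf, with
probability $1-O((1+b)^2/d)$.
\end{theorem}

\begin{proof}
A quarter-turn exchanges the two statements. The horizontal one says that
$\langle\sigma,\alpha\rangle$ is transitive. Suppose it is not. By
Theorem~\ref{tail} and Proposition~\ref{mixing}, apart from a negligible
contribution we have $k\le\kappa=\lfloor d^{2\gamma}\rfloor$, and some set
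$\Omega$ of $2j$ half-edges, with $1\le j\le C\kappa^2$, is invariant under
$\sigma$ and $\alpha$. There are at most $\beta_{2j}(2j)^j$ choices of
$\Omega$ and $\alpha|_\Omega$.

Fix one, and sum $W(D)/2^kk!$ over all its extensions with $k\le\kappa$. The
number of faces outside $\Omega$ has a fixed parity, and the sum is zero
unless this parity agrees with the sign of $\sigma$ outside $\Omega$. So we
may apply Proposition~\ref{replace} and Theorem~\ref{exact} to the complement
of $\Omega$, and repeat the proof of Theorem~\ref{Z} at $t=1$. The only
change is that the faces in $\Omega$ join those of the small graph in $Y_H$,
with role (b) or (c). The bound \eqref{Y} becomes
\[\|H\|\,(C(e+j)|z|)^{3(e+j)}\le\|H\|\,(2Ce|z|)^{3e}(2Cj|z|)^{3j}.\]
So the sum is $O((Cj)^{3j}(2d-2j-1)!!\,d^{-1/2})$. By \eqref{small} and
\eqref{total}, the probability of failure is $O(\Delta)$.
\end{proof}

\subsection{}
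The same argument extends to all of these components the law for heights
found in \cite{DGZZ} for the principal stratum.

\begin{theorem}
For fixed $m\ge1$ and $b\le d^{1/10000}$, all cylinders of a random
square-tiled surface in $\cC$ have height at most $m$ with probability
$\sqrt{m/(m+1)}+O((1+b)^2/d)$.
\end{theorem}

\begin{proof}
Replace $v(L)^2$ by $L\sum_{h\le m}e^{-hL}$. This is smaller, so every upper
bound above remains valid. The sum in \eqref{theta} now stops at $h=m$, so
$(1-2z)e^{2\theta(z)}$ tends to $m/(m+1)$ instead of $1$ as $z\to1/2$. Hence
the main term of \eqref{total} at $t=1$ is multiplied by $\sqrt{m/(m+1)}$.
\end{proof}

\end{document}
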